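\documentclass[11pt, a4paper]{article}

\usepackage[margin=1truein]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\usepackage{enumitem}
\setlist[enumerate]{label=(\arabic*),font=\upshape}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\symdif}{\mathbin{\triangle}}
\DeclareMathOperator{\Ord}{O}
\DeclareMathOperator{\conv}{conv}
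\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\type}{type}

\title{Weighted Matching and Linear Optimization\\ under Comparison Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study linear optimization over a set family when the weights are hidden and an oracle only reports which of two feasible sets is lighter.
Cohen-Addad et al.\ (2026) proved that polynomially many comparisons always suffice.
They obtained polynomial running time for several families, including bipartite matchings, and asked about general families that admit optimization and sampling oracles.

We give a polynomial-time algorithm for maximum-weight matching in general graphs in this model.
It rests on a polynomial-size formulation of a tangent cone in which every column is the difference of two matchings that the oracle can compare.
We also answer the general question negatively: optimization and sampling oracles do not rule out superpolynomial complexity $2^{\Omega(n^{1/4})}$ on $n$ elements.
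In contrast, an optimization oracle yields a quasi-polynomial-time algorithm whenever the polytope of the family is described by inequalities with polynomially bounded integer coefficients.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many problems in combinatorial optimization ask for a member of a family $\cF\subseteq2^E$ that minimizes or maximizes a linear weight $w(X)=\sum_{e\in X}w_e$.
Weighted matching is a central example.
Edmonds~\cite{edmonds} described its polytope and solved it in polynomial time by a primal-dual method, which adds, subtracts, and halves weights in order to maintain dual variables on vertices and odd sets.

Such arithmetic is unavailable when the objective is known only through preferences between solutions.
Cohen-Addad et al.~\cite{cohenaddad} formalized this situation by the \emph{comparison oracle}, which receives $X,Y\in\cF$ and returns the sign of $w(X)-w(Y)$.
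The weights are arbitrary real numbers, and in general they cannot be recovered even from all possible comparisons.
Building on Kane, Lovett, Moran, and Zhang~\cite{klmz}, they showed that $\tilde{\Ord}(n^2)$ comparisons identify an optimal member of any family, where $n\coloneqq|E|$.
That algorithm may take exponential time.
They gave polynomial-time algorithms for matroid bases, for matroid intersection and hence bipartite matching, for perfect matchings of complete bipartite graphs, and for shortest paths when walks may be compared.
Fox and Woodruff~\cite{fox} subsequently treated weighted minimum cut and symmetric submodular minimization.

The guiding question of~\cite{cohenaddad} is which problems can be solved \emph{efficiently} from comparisons.
None of the above polynomial-time algorithms covers non-bipartite matching.
Moreover, each of them is tailored to its family, and the authors of~\cite[Section~2.2]{cohenaddad} asked whether their general method can be implemented efficiently for families that admit an optimization oracle and a sampling oracle.

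Our approach to matching resembles one from a different oracle model.
In weighted matroid intersection under the minimum rank oracle, the exchangeability graphs used by the classical algorithms are hidden.
Oki~\cite{oki} solved this problem without recovering them.
He wrote down a small linear system for the tangent cone at the current solution, using only data visible to the oracle and with one block for each of polynomially many pairs of elements, and then applied linear programming.
In our setting the hidden object is the weight vector, together with the dual solution that it determines.

\subsection{Our Contributions}

Our first result concerns matchings.

\begin{theorem}\label{thm:matching}
There is a deterministic algorithm that, given a graph and a comparison oracle on its matchings, finds a maximum-weight matching in time polynomial in the size of the graph.
The same holds for a minimum-weight perfect matching of a complete graph when only perfect matchings may be compared.
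\end{theorem}

Like~\cite{oki}, we describe a tangent cone by a polynomial-size system with coefficients in $\{0,\pm1\}$ and one block for each pair of vertices.
Ventura and Eisenbrand~\cite{ventura} already gave a compact flow formulation for tangent cones of the perfect matching polytope, but its columns are not differences of matchings, so the oracle cannot evaluate their signs.
We pass instead to the Minkowski sum of the perfect matching polytopes of all vertex-deleted subgraphs, whose tangent cone turns out to be generated by polynomially many comparable differences.
The proof uses the edge values by which Cygan, Gabow, and Sankowski~\cite{cgs} recover blossoms from the weights of near-perfect matchings.
The step from this description to an algorithm is the dual ellipsoid method of~\cite{cohenaddad}.

Our second result needs no combinatorial information beyond a bound on the facets.
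The \emph{slack ratio} of a polytope is the largest ratio between two positive slacks of vertices with respect to the same facet.
If $\conv\cF$ is described by inequalities with integer coefficients of absolute value at most $C$, then its slack ratio is at most $nC$.

\begin{theorem}\label{thm:general}
There is a deterministic algorithm that, given a linear optimization oracle and a comparison oracle for $\cF$ and an integer upper bound $\Delta$ on the slack ratio of $\conv\cF$, finds a minimum-weight member of $\cF$.
It makes $(n\Delta)^{\Ord(1)}$ comparisons and runs in time $2^{\Ord(\log^5(2n\Delta))}$, including the calls to the linear optimization oracle.
\end{theorem}

The perfect matching, $T$-join, and common base polytopes have descriptions with coefficients in $\{0,\pm1\}$, and linear optimization over them takes polynomial time~\cite[Chapters~25, 26, 29, and~41]{schrijver}.
For common bases, the minimum rank oracle suffices for this purpose~\cite{oki}.
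We therefore obtain the following.

\begin{corollary}\label{cor:examples}
For each of the following families, a minimum-weight member can be found in quasi-polynomial time by comparing only its members: the perfect matchings of an arbitrary graph, the $T$-joins of an arbitrary graph, and the common bases of two matroids given by the minimum rank oracle.
\end{corollary}

Here we work on the polar side.
We cover all weight vectors consistent with the oracle's answers by the convex hull of an explicit list, obtained by branching on a few positions of a sorted list of solutions.
The dyadic norm used for this purpose is familiar from continual counting~\cite{dnpr}, the rounding is a form of Maurey's empirical method~\cite{pisier}, and the determinant potential is standard in online learning~\cite{aps}.
Fixing one facet per round follows Tardos~\cite{tardos}.

Our third result shows that some assumption on the polytope is necessary, and answers the question of~\cite{cohenaddad} negatively.

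\begin{theorem}\label{thm:lower}
The following statements hold.
\begin{enumerate}
\item For infinitely many $n$, every randomized algorithm that finds a minimum-weight member of an arbitrary $\cF\subseteq2^E$ with probability at least $1/2$ needs $2^{\Omega(n^{1/4})}$ oracle calls in the worst case, even if it has comparison, linear optimization, membership, and uniform sampling oracles.
\item There is an explicitly given class of families for which linear optimization and membership testing take polynomial time, but which has no deterministic polynomial-time comparison algorithm unless $\mathrm{P}=\mathrm{NP}$.
\end{enumerate}
\end{theorem}

The proof hides a single feasible set, in the tradition of the lower bounds for matroid matching~\cite{jensen}.
We do not know whether the running time in Theorem~\ref{thm:general} can be made polynomial in $n$ and $\Delta$.
In particular, for perfect matchings of an arbitrary graph our bound is only quasi-polynomial.

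\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and recalls two algorithmic tools.
Section~\ref{sec:cone} derives the formulation of the tangent cone, from which Section~\ref{sec:algorithm} obtains Theorem~\ref{thm:matching}.
Sections~\ref{sec:general} and~\ref{sec:lower} prove Theorems~\ref{thm:general} and~\ref{thm:lower}, respectively.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
The ground set is $E=\{e_1,\dots,e_n\}$, and $\cF\subseteq2^E$ is nonempty.
We write $\chi_X$ for the incidence vector of $X\subseteq E$ and identify $X$ with $\chi_X$ where no confusion can arise.
We abbreviate $X\cup\{e\}$ and $X\setminus\{e\}$ to $X+e$ and $X-e$.
A \emph{linear optimization oracle} receives $c\in\Q^E$ and returns a member $X$ of $\cF$ minimizing $c(X)$.

\paragraph{Tie-breaking.}
As in~\cite{oki}, put $\eta_{e_i}\coloneqq2^i$.
For $c\in\R^E$ and small $\varepsilon>0$, the vector $c+\varepsilon\eta$ gives distinct values to distinct subsets of $E$ and preserves every strict inequality $c(X)<c(Y)$.
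If $c$ is rational, a suitable $\varepsilon$ of polynomial encoding length can be computed from a common denominator of its entries.
For the hidden vector $w$, a comparison under $w+\varepsilon\eta$ is simulated by one oracle call, with ties broken by $\eta$.

\paragraph{Tangent cones and slacks.}
The \emph{tangent cone} of a polytope $P$ at a vertex $q$ is the cone generated by $P-q$.
A linear function attains its minimum over $P$ at $q$ exactly when it is nonnegative on this cone.
If a vertex of a Minkowski sum is written as a sum of vertices of the summands, then its tangent cone is the sum of their tangent cones.

A \emph{slack function} of a facet of $P$ is an affine function that is nonnegative on $P$ and vanishes on $P$ exactly along that facet.
Its restriction to $P$ is unique up to a positive factor.
Thus, $P$ has slack ratio at most $\Delta$ if $s(X)\le\Delta s(Y)$ for every slack function $s$ and all vertices $X,Y$ with $s(Y)>0$.
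This property passes to every face of $P$, because each facet of a face is its intersection with a facet of $P$.

\paragraph{The ellipsoid method.}
We use two results of Gr\"otschel, Lov\'asz, and Schrijver.

\begin{proposition}[{see~\cite[Theorem~3.2.1]{gls}}]\label{prop:ellipsoid}
Let $0<r_0\le1\le r_1$ be given, and let $B\subseteq\R^n$ be an unknown ball of radius $r_0$ all of whose points have norm at most $r_1$.
Suppose that a procedure, on input $c\in\Q^n$, either halts or returns a nonzero $a\in\{0,\pm1\}^n$ with $a^\top z\le a^\top c$ for all $z\in B$.
Then the ellipsoid method reaches an input on which the procedure halts.
Its running time, the number of calls, and the encoding lengths of the inputs are polynomial in $n$ and $\log(r_1/r_0)$.
\end{proposition}

\begin{proposition}[{see~\cite[Theorems~6.4.9 and~6.5.14]{gls}}]\label{prop:facets}
Let $Q\subseteq\R^d$ be a full-dimensional $0/1$ polytope given by a linear optimization oracle, and let $y$ be a rational affine function.
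In oracle-polynomial time, one can compute slack functions $s_i$ of at most $d$ facets of $Q$ and numbers $\lambda_i\ge0$ such that $y=\min_Qy+\sum_i\lambda_is_i$.
Each $s_i$ has encoding length polynomial in $d$.
\end{proposition}

\section{Formulation of Tangent Cones for Matchings}\label{sec:cone}

In this section, $E$ is the edge set of the complete graph on a set $U$ of odd size at least three.
For $x\in U$, let $\cM_x$ be the family of perfect matchings of $U-x$.
Fix $c\in\R^E$ that gives distinct values to distinct subsets of $E$, and let $M_x$ be the $c$-minimum member of $\cM_x$.
Let $T$ be the tangent cone of $\sum_{x\in U}\conv\cM_x$ at $\sum_{x\in U}\chi_{M_x}$.
It is generated by the exponentially many vectors $\chi_N-\chi_{M_x}$ with $x\in U$ and $N\in\cM_x$.
We show that $\Ord(|U|^3)$ of them suffice.

\subsection{The Cycle of a Pair}

\begin{lemma}\label{lem:path}
For distinct $u,v\in U$, the set $M_u\symdif M_v$ is a $u$--$v$ path of even length.
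\end{lemma}

\begin{proof}
The symmetric difference consists of an even alternating $u$--$v$ path and some alternating cycles.
The two halves of such a cycle have different $c$-weights, so switching along it would improve $M_u$ or $M_v$.
Hence there is no cycle.
\end{proof}

For $e=uv\in E$, the edge $e$ lies in neither $M_u$ nor $M_v$.
Thus, $C_e\coloneqq(M_u\symdif M_v)+e$ is an odd cycle, and $M_u\cap M_v$ is a perfect matching of the vertices outside $C_e$.
For $x\in V(C_e)$, let $N_{e,x}\in\cM_x$ be the union of $M_u\cap M_v$ and the unique perfect matching of the path obtained from $C_e$ by deleting $x$.
In particular, $N_{e,u}=M_u$ and $N_{e,v}=M_v$.

We call $w\in\R^E$ \emph{stable} if
\begin{align}\label{eq:stable}
w(M_x)\le w(N_{e,x})\qquad(e\in E,\ x\in V(C_e)).
\end{align}
Given $w$, define $t(uv)\coloneqq w_{uv}+w(M_u)+w(M_v)$ for $uv\in E$.

\begin{lemma}\label{lem:cycle}
If $w$ is stable, then $t(f)\le t(e)$ for all $e\in E$ and $f\in C_e$.
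\end{lemma}

\begin{proof}
Let $e=uv$ and $f=xy$.
The edge $f$ and the matchings of $C_e$ that miss exactly $x$ and exactly $y$ partition $C_e$.
Therefore,
\[
w_f+w(N_{e,x})+w(N_{e,y})=w(C_e)+2w(M_u\cap M_v).
\]
The right-hand side does not depend on $f$, and the choice $f=e$ shows that it equals $t(e)$.
By~\eqref{eq:stable}, the left-hand side is at least $t(f)$.
\end{proof}

\subsection{Threshold Graphs}

For $\theta\in\R$, let $E_\theta\coloneqq\{e\in E\mid t(e)\le\theta\}$.

\begin{lemma}\label{lem:threshold}
If $w$ is stable, then $M_v\cap E_\theta$ is a maximum-cardinality matching of the graph $(U,E_\theta)$ for all $v\in U$ and $\theta\in\R$.
\end{lemma}

\begin{proof}
Let $(A,E_A)$ be a connected component of $(U,E_\theta)$.
It suffices to show that $|M_v\cap E_A|=(|A|-1)/2$.

If $uu'\in E_A$, then Lemmas~\ref{lem:path} and~\ref{lem:cycle} give $M_u\symdif M_{u'}\subseteq E_A$.
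By connectivity, the set $O\coloneqq M_u\setminus E_A$ is the same for all $u\in A$.
Since each $x\in A$ is missed by $M_x$, the set $O$ covers no vertex of $A$.
Hence, $M_u\cap E_A$ is a perfect matching of $A-u$ for every $u\in A$.
This settles the case $v\in A$.

Let $v\notin A$ and choose $u\in A$.
Follow the path $M_v\symdif M_u$ from $v$ up to its first vertex $x$ in $A$, and call this subpath $W$.
No edge of $W$ belongs to $E_A$, and $M_u$ and $M_x$ agree outside $E_A$.
Thus, $W\subseteq M_v\symdif M_x$.
Both sets are $v$--$x$ paths, so they are equal.
It follows that $M_v\cap E_A=M_x\cap E_A$, which has the required size.
\end{proof}

\subsection{The Formulation}

\begin{theorem}\label{thm:cone}
The tangent cone $T$ is the projection onto the $z$-coordinates of the solution set of
\[
z=\sum_{e\in E}\ \sum_{x\in V(C_e)}\lambda_{e,x}\bigl(\chi_{N_{e,x}}-\chi_{M_x}\bigr),\qquad\lambda\ge0.
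\]
Equivalently, $w\in\R^E$ is stable if and only if $M_x$ minimizes $w$ over $\cM_x$ for every $x\in U$.
\end{theorem}

\begin{proof}
The two statements are equivalent by Farkas' lemma, and the ``if'' part is immediate from $N_{e,x}\in\cM_x$.
Suppose that $w$ is stable, and let $N\in\cM_v$.
We have $|N|=|M_v|$, and Lemma~\ref{lem:threshold} gives $|N\cap E_\theta|\le|M_v\cap E_\theta|$ for every $\theta$.
Thus, for every $i$, the $i$th smallest $t$-value in $M_v$ is at most the $i$th smallest $t$-value in $N$.
In particular, $t(M_v)\le t(N)$.
Every $N'\in\cM_v$ satisfies $t(N')=w(N')+\sum_{u\in U-v}w(M_u)$, and hence $w(M_v)\le w(N)$.
\end{proof}

\section{The Matching Algorithm}\label{sec:algorithm}

We first consider perfect matchings of a complete graph on at least four vertices.
Write its vertex set as $U+\star$, and let $E'$ be its edge set.
Adding the edge $x\star$ turns every member of $\cM_x$ into a perfect matching.
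Each inequality in~\eqref{eq:stable} can therefore be checked by one comparison.

\subsection{Algorithm Description}

We run the ellipsoid method in the space of weight vectors, with Algorithm~\ref{alg:test} as the procedure in Proposition~\ref{prop:ellipsoid}.

\begin{algorithm}[ht]
\caption{Testing a trial weight vector}\label{alg:test}
\begin{algorithmic}[1]
\Require $c\in\Q^{E'}$ and the comparison oracle for $w\in\R^{E'}$
\Ensure a $w$-minimum perfect matching, or $a\in\{0,\pm1\}^{E'}$ with $a^\top w<0\le a^\top c$
\State Compute $M_x$ $(x\in U)$ with respect to $c+\varepsilon\eta$, and form all $N_{e,x}$
\State Among the perfect matchings $M_x+x\star$ $(x\in U)$, let $M^\circ$ be one of minimum $c$-weight
\State Form all pairs $(X,Y)$ of the shapes $(M_x+x\star,\ N_{e,x}+x\star)$ and $(M^\circ,\ M_x+x\star)$
\If{the oracle reports $w(X)>w(Y)$ for one of these pairs}
\State \Return $a\coloneqq\chi_Y-\chi_X$
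\EndIf
\State Halt and output $M^\circ$
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

\begin{lemma}\label{lem:test}
Algorithm~\ref{alg:test} is correct and runs in time polynomial in $|U|$ and the encoding length of $c$.
\end{lemma}

\begin{proof}
The matchings $M_x$ are computed by Edmonds' algorithm, and there are $\Ord(|U|^3)$ pairs.
Every pair satisfies $c(X)\le c(Y)$, so a returned vector $a$ has the stated property.
If no vector is returned, then the restriction of $w$ to the edges within $U$ is stable.
By Theorem~\ref{thm:cone}, $M_x+x\star$ is then a lightest perfect matching containing $x\star$, for each $x\in U$.
The pairs of the second shape show that $M^\circ$ is a lightest one among these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Put $n\coloneqq|E'|$.
Consider the system consisting of $a^\top z\le-1$ for all $a\in\{0,\pm1\}^{E'}$ with $a^\top w<0$.
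A large multiple of $w$ solves it.
By Cramer's rule, it also has a solution $z_0$ with $\|z_0\|_\infty\le n!$.
Let $B$ be the ball of radius $1/(2n)$ around $z_0$.
Every vector $a$ returned by Algorithm~\ref{alg:test} satisfies $a^\top z<0\le a^\top c$ for all $z\in B$.
By Proposition~\ref{prop:ellipsoid} and Lemma~\ref{lem:test}, we obtain a minimum-weight perfect matching in time polynomial in $n$.

Now let $G$ be an arbitrary graph with $k\ge2$ vertices.
Add $k$ new vertices and complete the graph.
Give each edge $e$ of $G$ the weight $-w_e$, and give all other edges weight zero.
The map $N\mapsto N\cap E(G)$ sends the perfect matchings of the complete graph onto the matchings of $G$, because the uncovered vertices of $G$ can be matched to new vertices and the remaining new vertices can be paired up.
This map negates weights.
Hence, it allows us to simulate every comparison, and it sends a minimum-weight perfect matching to a maximum-weight matching of $G$.
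\end{proof}

\section{Polytopes with Small Slack Ratio}\label{sec:general}

In this section, we prove Theorem~\ref{thm:general}.
After tie-breaking, we may assume that $w$ gives distinct values to distinct sets.
Let $X^*$ be the minimum-weight member of $\cF$, and put $R\coloneqq3n\Delta$.

The algorithm maintains a face $Q$ of $\conv\cF$ containing $X^*$.
Each \emph{round} replaces $Q$ by one of its facets, so there are at most $n$ rounds.
Linear optimization over $Q$ is a lexicographic optimization over $\cF$, first for the slack functions of the facets chosen so far and then for the given objective.
It takes one oracle call with an objective of polynomial encoding length.

Let $d\ge1$ be the dimension of $Q$.
At the start of a round, we find $d+1$ affinely independent vertices of $Q$ by repeatedly minimizing and maximizing a direction orthogonal to the affine hull found so far and to the equations of $Q$ found so far.
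We then keep $d$ coordinates that parametrize the affine hull.
Thus, we regard $Q$ as a full-dimensional $0/1$ polytope in $\R^d$ and $w$ as an affine function on $\R^d$.

\subsection{Covering the Consistent Weights}

Let $L=(X_0,\dots,X_m)$ be a list of distinct vertices of $Q$ that affinely span $\R^d$, sorted by increasing $w$.
For an affine function $y$, write $y_j\coloneqq y(X_j)$.
We identify $y$ with the sequence $(y_0,\dots,y_m)$, which determines it.
The normalized weights consistent with the order of $L$ form the polytope
\[
K\coloneqq\{\,y\text{ affine}\mid 1=y_0\le y_1\le\dots\le y_m=R^2\,\}.
\]
It contains the unknown function
\[
y^*\coloneqq1+(R^2-1)\,\frac{w(\cdot)-w(X_0)}{w(X_m)-w(X_0)}.
\]
Since $K$ may have exponentially many vertices, we enclose it in a larger polytope that has fewer.

For a sequence $z\in\R^{m+1}$, let $\var(z)$ be the maximum of $\bigl(\sum_i(z_{b_i}-z_{a_i})^2\bigr)^{1/2}$ over all choices of indices $a_1<b_1\le a_2<b_2\le\cdots$.
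This is a seminorm.
Put $\ell\coloneqq\lfloor\log_2m\rfloor+1$, and note that $\ell\le n$ because $m<2^n$.

\begin{lemma}\label{lem:cover}
There is a family $\cU$ of at most $(m+2)^{\Ord(\ell^2\log^2R)}$ rational affine functions with the following properties.
\begin{enumerate}
\item Every $u\in\cU$ satisfies $\var(u)\le8\ell R^4$.
\item Every $y\in K$ is a convex combination of functions $u\in\cU$ that satisfy $u_j\ge y_j/2$ for all $j$.
\end{enumerate}
The family can be listed from $L$ in time polynomial in $m$, $d$, and $\log R$ per member.
\end{lemma}

\begin{proof}
Put $\kappa\coloneqq1/(128\ell^2\lceil\log_2(2R^2)\rceil)$.
Let $g$ be the least integer with $(1+\kappa)^g\ge R^2$, so that $g=\Ord(\ell^2\log^2R)$.
The \emph{grid} is the set $\{(1+\kappa)^i\mid0\le i\le g\}\subseteq[1,2R^2]$.
A \emph{profile} is a nondecreasing sequence of $m+1$ grid values.
There are at most $(m+2)^g$ profiles.

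Let $\cD$ be the set of pairs $(a,b)=(i2^p,(i+1)2^p)$ with integers $i,p\ge0$ and $b\le m$.
We call $p$ the \emph{level} of the pair; there are $\ell$ levels.
Every interval $[0,j]$ with $j\le m$ splits into at most $\ell$ intervals from $\cD$.
Every subinterval of $[0,m]$ with integer ends splits into at most $2\ell$ of them.
For a profile $\omega$, define a Euclidean norm on $\R^{m+1}$ by
\[
\|z\|_\omega^2\coloneqq\Bigl(\frac{z_0}{\omega_0}\Bigr)^2+\sum_{(a,b)\in\cD}\Bigl(\frac{z_b-z_a}{\omega_b}\Bigr)^2.
\]
The two splittings and the Cauchy--Schwarz inequality give
\begin{align}\label{eq:dyadic}
|z_j|\le\omega_j\sqrt{2\ell}\,\|z\|_\omega,\qquad\var(z)\le2R^2\sqrt{2\ell}\,\|z\|_\omega.
\end{align}
Let $\Pi_\omega$ be the orthogonal projection, with respect to this norm, onto the subspace of sequences that come from affine functions.
We define
\[
\cU\coloneqq\{\,\Pi_\omega\beta\mid\omega\text{ and }\beta\text{ are profiles}\,\}.
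\]
The bounds on the size and the running time follow, since each member is the solution of a rational least-squares problem.

We prove (1).
As $\omega_j\ge1$ and $\beta$ is nondecreasing, each level contributes at most $(2R^2)^2$ to $\|\beta\|_\omega^2$, and so does the first term.
Hence, $\|\Pi_\omega\beta\|_\omega\le\|\beta\|_\omega\le2R^2\sqrt{2\ell}$, and~\eqref{eq:dyadic} yields (1).

We prove (2).
Given $y\in K$, let $\omega_j$ be the least grid value that is at least $y_j$.
Then $\omega$ is a profile with $y_j\le\omega_j\le2y_j$.
Draw a single $\tau\in[0,1)$ uniformly at random, and define $\beta$ as follows.
If $y_j$ is a grid value, put $\beta_j\coloneqq y_j$.
Otherwise, let $h<y_j<h'$ be the neighboring grid values, and put $\beta_j\coloneqq h'$ if $\tau<(y_j-h)/(h'-h)$ and $\beta_j\coloneqq h$ if not.
Then $\beta$ is always a profile, its expectation is $y$, and
\[
\beta_0=y_0,\qquad\beta_j\le\omega_j,\qquad|\beta_j-y_j|\le\kappa y_j.
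\]
Since $\omega$ does not depend on $\tau$, the expectation of $u\coloneqq\Pi_\omega\beta$ is $\Pi_\omega y=y$.

It remains to bound $u-y=\Pi_\omega z$, where $z\coloneqq\beta-y$.
For $(a,b)\in\cD$, we have both $|z_b-z_a|/\omega_b\le2\kappa$ and
\[
\frac{|z_b-z_a|}{\omega_b}\le\frac{\beta_b-\beta_a}{\beta_b}+\frac{y_b-y_a}{y_b}\le\ln\frac{\beta_b}{\beta_a}+\ln\frac{y_b}{y_a}.
\]
On each level, the logarithms telescope to at most $2\ln(2R^2)$.
Multiplying the two bounds and summing gives $\|z\|_\omega^2\le4\kappa\ell\ln(2R^2)\le1/(32\ell)$.
By~\eqref{eq:dyadic},
\[
|u_j-y_j|\le2y_j\sqrt{2\ell}\,\|z\|_\omega\le y_j/2.\qedhere
\]
\end{proof}

\subsection{Algorithm Description}

Let $j^\circ$ be the largest index for which some $y\in K$ satisfies $y_{j^\circ}\le R$, and let $y^\circ$ be a vertex of $K$ with this property.
Both are found by linear programming.
By this choice,
\begin{align}\label{eq:split}
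y^\circ_j\le R\quad(j\le j^\circ),\qquad y^*_j>R\quad(j>j^\circ).
\end{align}
The \emph{test functions} of $L$ are $y^\circ$ and $2Ru-y^\circ$ for $u\in\cU$.
Since $\var(y^\circ)\le R^2$ and $\ell\le n\le R/3$, Lemma~\ref{lem:cover} shows that every test function $\varphi$ satisfies
\begin{align}\label{eq:variation}
\var(\varphi)\le16\ell R^5+R^2\le6R^6.
\end{align}
Algorithm~\ref{alg:round} enlarges $L$ until no test function is much smaller on $Q$ than on $L$.
It then selects a facet from a dual solution for $y^\circ$.

\begin{algorithm}[ht]
\caption{One round}\label{alg:round}
\begin{algorithmic}[1]
\Require a face $Q$ of dimension $d\ge1$ that contains $X^*$
\Ensure a facet of $Q$ that contains $X^*$
\State Let $L$ consist of $d+1$ affinely independent vertices of $Q$, sorted by comparisons
\State Compute $y^\circ$ and $\cU$ for the current list $L$\label{line:restart}
\For{each test function $\varphi$}
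\State Find a vertex $X$ of $Q$ minimizing $\varphi$
\If{$\varphi(X)<\min_j\varphi(X_j)-1$}
\State Insert $X$ into $L$ by comparisons, and go to Line~\ref{line:restart}
\EndIf
\EndFor
\State Write $y^\circ=\min_Qy^\circ+\sum_i\lambda_is_i$ by Proposition~\ref{prop:facets}
\State \Return the facet of an $s_i$ that maximizes $\lambda_is_i(X_m)$
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

\begin{lemma}\label{lem:facet}
The facet returned by Algorithm~\ref{alg:round} contains $X^*$.
\end{lemma}

\begin{proof}
Consider the final list.
By Lemma~\ref{lem:cover}, $y^*$ is a convex combination of functions $u\in\cU$ with $u_j\ge y^*_j/2$ for all $j$.
For each such $u$, we have $2Ru_j-y^\circ_j\ge Ry^*_j-y^\circ_j\ge0$ for all $j$.
Indeed, this follows from~\eqref{eq:split}, together with $y^*_j\ge1$ if $j\le j^\circ$ and $y^\circ_j\le R^2$ if $j>j^\circ$.
As no vertex was inserted, $2Ru-y^\circ\ge-1$ holds on all of $Q$.
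Taking the convex combination gives $2Ry^*-y^\circ\ge-1$ on $Q$.
Since $y^*(X^*)\le y^*(X_0)=1$, we obtain
\begin{align}\label{eq:low}
y^\circ(X^*)\le2R+1.
\end{align}

The test for $y^\circ$ shows that $0\le\min_Qy^\circ\le1$.
As $y^\circ(X_m)=R^2$, the selected index $i$ satisfies $\lambda_is_i(X_m)\ge(R^2-1)/n$.
Every vertex $X$ of $Q$ with $s_i(X)>0$ therefore satisfies
\[
y^\circ(X)\ge\lambda_is_i(X)\ge\frac{\lambda_is_i(X_m)}{\Delta}\ge\frac{R^2-1}{n\Delta}\ge3R-1>2R+1.
\]
By~\eqref{eq:low}, $s_i(X^*)=0$.
\end{proof}

\begin{lemma}\label{lem:length}
Throughout Algorithm~\ref{alg:round}, we have $m=R^{\Ord(1)}$.
\end{lemma}

\begin{proof}
Let $Y_0,Y_1,\dots$ be the listed vertices in the order of their arrival, starting with the $d+1$ initial ones.
For the analysis only, label every vertex of $Q$ by its rank in the $w$-order, written as a string of $n$ bits.
For $i\ge1$, choose $p(i)<i$ so that the common prefix $\pi_i$ of the labels of $Y_i$ and $Y_{p(i)}$ is as long as possible.
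Put $\gamma_i\coloneqq Y_i-Y_{p(i)}\in\{0,\pm1\}^d$ and $H_m\coloneqq\sum_{i=1}^m\gamma_i\gamma_i^\top$.

The prefixes $\pi_i$ are distinct.
Indeed, suppose that $\pi_i=\pi_{i'}$ with $i<i'$.
The labels of $Y_i$ and $Y_{p(i)}$ continue this prefix with different bits, so one of them shares a longer prefix with the label of $Y_{i'}$, a contradiction.

The vertices with a given prefix form an interval of the $w$-order, and distinct prefixes of equal length give disjoint intervals.
There are $n$ possible lengths.
Hence, if $\varphi$ is a test function of the list $\{Y_0,\dots,Y_m\}$ and $a$ is its linear part, then~\eqref{eq:variation} gives
\[
a^\top H_ma=\sum_{i=1}^m\bigl(\varphi(Y_i)-\varphi(Y_{p(i)})\bigr)^2\le n\var(\varphi)^2\le12R^{13}.
\]

The vectors $\gamma_1,\dots,\gamma_d$ are linearly independent.
Thus, $H_m$ is a positive definite integer matrix for $m\ge d$, and $\det H_d\ge1$.
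If $\varphi$ causes the insertion of $Y_{m+1}$, then $|a^\top\gamma_{m+1}|>1$.
By the Cauchy--Schwarz inequality,
\[
\frac{\det H_{m+1}}{\det H_m}=1+\gamma_{m+1}^\top H_m^{-1}\gamma_{m+1}\ge1+\frac{(a^\top\gamma_{m+1})^2}{a^\top H_ma}\ge1+\frac1{12R^{13}}.
\]
On the other hand, the trace of $H_m$ is at most $md$, so $\det H_m\le m^d$.
Therefore, $m-d\le24R^{13}d\ln m$, which implies $m=\Ord(R^{14}\log R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:facet}, at most $n$ rounds reduce $Q$ to the vertex $X^*$.
Comparisons are used only to keep $L$ sorted, so their number is $R^{\Ord(1)}$ by Lemma~\ref{lem:length}.
The same lemma gives $\ell=\Ord(\log R)$, and hence $|\cU|=2^{\Ord(\log^5R)}$.
Each test function is computed and minimized in time $R^{\Ord(1)}$, and the test functions are recomputed $R^{\Ord(1)}$ times.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

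We construct a family $\cF_0$ and $2^k$ further sets $Z_\sigma$.
A linear objective can prefer at most one of the sets $Z_\sigma$ to all of $\cF_0$.
Moreover, each $Z_\sigma$ is optimal for some weights under which the order of $\cF_0$ does not depend on $\sigma$.

\subsection{The Construction}

Let $k\ge1$, $\rho\coloneqq4k+1$, and $r\coloneqq\rho+1$.
We call $1,\dots,2k$ \emph{literals}, where $2i-1$ and $2i$ belong to the $i$th variable.
An \emph{assignment} is a set $\sigma$ that contains exactly one literal of each variable.
Let
\[
I\coloneqq\{0\}\cup\{(j,b)\mid1\le j\le2k,\ 0\le b\le j\},
\]
and denote the unit vectors of $\Z^I$ by $\mathbf e_a$ $(a\in I)$.
Let $D\subseteq\Z^I$ consist of the zero vector and the vectors
\begin{alignat*}{2}
g_i&\coloneqq\mathbf e_{2i-1,0}+\mathbf e_{2i,0}+2\mathbf e_0&\qquad&(1\le i\le k),\\
h_{j,b}&\coloneqq\rho\,\mathbf e_{j,b}-\mathbf e_{j,b+1}&&(1\le j\le2k,\ 0\le b<j),\\
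q_j&\coloneqq\mathbf e_{j,j}&&(1\le j\le2k).
\end{alignat*}

The ground set $E$ is a disjoint union of classes $E_a$ $(a\in I)$.
Each class consists of $r$ copies of every literal and one spare element.
Thus, $n=\Theta(k^4)$.
For $X\subseteq E$, define $\type(X)\coloneqq(|X\cap E_a|-kr)_{a\in I}$, and put
\[
\cF_0\coloneqq\{X\subseteq E\mid\type(X)\in D\}.
\]
Linear optimization over $\cF_0$ takes polynomial time: for each $p\in D$, choose the $kr+p_a$ cheapest elements of every class $E_a$.

For an assignment $\sigma$, let $Z_\sigma$ consist of all copies, in all classes, of the literals in $\sigma$, together with the spare elements of $E_0$ and of $E_{j,0}$ $(j\in\sigma)$.
Then $\type(Z_\sigma)=\mathbf e_0+\sum_{j\in\sigma}\mathbf e_{j,0}$, which does not belong to $D$.

\begin{lemma}\label{lem:midpoint}
If assignments $\sigma$ and $\tau$ differ in exactly one variable, then $(\chi_{Z_\sigma}+\chi_{Z_\tau})/2\in\conv\cF_0$.
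\end{lemma}

\begin{proof}
Let $i$ be that variable.
The average of the two types is $\bar p\coloneqq g_i/2+\sum_{j\in\sigma\cap\tau}\mathbf e_{j,0}$.
We have
\[
\mathbf e_{j,0}=\sum_{b=0}^{j-1}\rho^{-b-1}h_{j,b}+\rho^{-j}q_j,
\]
where the coefficients sum to at most $2/(\rho-1)=1/(2k)$.
Hence, $\bar p$ is a nonnegative combination of members of $D$ with total coefficient at most one.
As $0\in D$, there is a random vector $p\in D$ with expectation $\bar p$.

Let $F_a\coloneqq(Z_\sigma\symdif Z_\tau)\cap E_a$, so that $|F_a|\ge2r$.
Given $p$, form $X$ from $Z_\sigma\cap Z_\tau$ by adding, for each $a\in I$, a uniformly random subset of $F_a$ of size
\[
kr+p_a-|Z_\sigma\cap Z_\tau\cap E_a|=|F_a|/2+p_a-\bar p_a.
\]
This integer lies between $0$ and $|F_a|$ because $|p_a-\bar p_a|\le\rho+1=r$.
The set $X$ has type $p$, so it belongs to $\cF_0$.
Each element of $F_a$ is chosen with probability $1/2$, and thus the expectation of $\chi_X$ is the midpoint.
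\end{proof}

\begin{lemma}\label{lem:unique}
Given $c\in\Q^E$, one can compute in polynomial time an assignment $\sigma(c)$ such that $c(Z_\sigma)\ge\min_{X\in\cF_0}c(X)$ for all $\sigma\ne\sigma(c)$.
\end{lemma}

\begin{proof}
We can write $c(Z_\sigma)=c'_0+\sum_{j\in\sigma}c'_j$, where each $c'_j$ is an explicit sum of entries of $c$.
Let $\sigma(c)$ contain a literal with the smaller value of $c'_j$ for each variable.
If $c(Z_\sigma)<\min_{X\in\cF_0}c(X)$, then Lemma~\ref{lem:midpoint} implies that changing any one variable strictly increases $c(Z_\sigma)$.
This forces $\sigma=\sigma(c)$.
\end{proof}

Define $w^\sigma\in\Z^E$ to be constant on each class.
Its value is $-(k+1)$ on $E_0$.
On $E_{j,b}$, its value is $\rho^b$ if $j\in\sigma$ and $(2k+1)\rho^b$ otherwise.

\begin{lemma}\label{lem:weights}
The outcome of a $w^\sigma$-comparison between two members of $\cF_0$ does not depend on $\sigma$.
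Moreover, $Z_\sigma$ is strictly lighter under $w^\sigma$ than every member of $\cF_0$ and every $Z_\tau$ with $\tau\ne\sigma$.
\end{lemma}

\begin{proof}
Up to an additive constant, $w^\sigma(X)$ is the inner product of $\type(X)$ with the vector of class weights.
This inner product is zero for the types $0$, $g_i$, and $h_{j,b}$, and it lies in $[\rho^j,\rho^{j+1})$ for the type $q_j$.
This proves the first statement.
For $Z_\tau$, the inner product is $-1+2k|\tau\setminus\sigma|$, which proves the second.
\end{proof}

\subsection{Proof of the Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(1) Choose $\sigma$ uniformly at random, and consider $\cF\coloneqq\cF_0\cup\{Z_\sigma\}$ with weights $w^\sigma$.
The only correct output is $Z_\sigma$.
The linear optimization oracle returns a fixed optimal member of $\cF_0$ unless $Z_\sigma$ is strictly better.
The comparison oracle rejects infeasible arguments.
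The sampler returns $Z_\sigma$ with probability $1/|\cF|\le2^{-k}$, and a uniformly random member of $\cF_0$ otherwise.

Couple a run on this instance with a \emph{reference run}, which uses the same random bits and whose oracles answer for $\cF_0$ alone.
By Lemma~\ref{lem:weights}, the reference run is independent of $\sigma$.
The two runs agree until the sampler returns $Z_\sigma$, or $Z_\sigma$ is passed to the membership or comparison oracle, or an objective $c$ with $\sigma(c)=\sigma$ is passed to the linear optimization oracle; here we use Lemma~\ref{lem:unique}.
Each call of the reference run triggers one of these events with probability at most $2\cdot2^{-k}$.
The output of the reference run equals $Z_\sigma$ with probability at most $2^{-k}$.
An algorithm that makes at most $N$ calls therefore succeeds with probability at most $(2N+1)2^{-k}$.
Since $k=\Theta(n^{1/4})$, the claim follows.

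(2) For a CNF formula $\Phi$ with $k$ variables, put $\cF_\Phi\coloneqq\cF_0\cup\{Z_\sigma\mid\sigma\text{ satisfies }\Phi\}$.
Membership is easily tested.
To minimize $c$ over $\cF_\Phi$, it suffices by Lemma~\ref{lem:unique} to optimize over $\cF_0$ and to examine the single set $Z_{\sigma(c)}$.

Suppose that a deterministic polynomial-time comparison algorithm exists for these families, with $\Phi$ as its input.
Run it up to its time bound, answering comparisons within $\cF_0$ by the common order of Lemma~\ref{lem:weights}.
Declare $\Phi$ satisfiable if and only if the algorithm queries or outputs a set $Z_\tau$ such that $\tau$ satisfies $\Phi$.
If $\Phi$ has a satisfying assignment $\sigma$, then, until this happens, the simulation is the run for the weights $w^\sigma$.
That run must output $Z_\sigma$.
Hence, the simulation decides satisfiability in polynomial time.
\end{proof}

\begin{thebibliography}{99}

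\bibitem{aps}
Y.~Abbasi-Yadkori, D.~P\'al, and C.~Szepesv\'ari.
Improved algorithms for linear stochastic bandits.
In \emph{Advances in Neural Information Processing Systems 24}, 2011.

\bibitem{cohenaddad}
V.~Cohen-Addad, T.~d'Orsi, A.~Gupta, G.~Guruganesh, E.~Lee, R.~Paes~Leme, D.~Panigrahi, M.~R.~Pittu, J.~Schneider, and D.~P.~Woodruff.
Combinatorial optimization using comparison oracles.
In \emph{Proceedings of STOC}, 2026. Section numbers refer to arXiv:2511.15142.

\bibitem{cgs}
M.~Cygan, H.~N.~Gabow, and P.~Sankowski.
Algorithmic applications of Baur--Strassen's theorem: Shortest cycles, diameter, and matchings.
\emph{Journal of the ACM}, 62(4), 2015.

\bibitem{dnpr}
C.~Dwork, M.~Naor, T.~Pitassi, and G.~N.~Rothblum.
Differential privacy under continual observation.
In \emph{Proceedings of STOC}, 2010.

\bibitem{edmonds}
J.~Edmonds.
Maximum matching and a polyhedron with $0,1$-vertices.
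\emph{Journal of Research of the National Bureau of Standards}, 69B:125--130, 1965.

\bibitem{fox}
J.~Fox and D.~P.~Woodruff.
Symmetric submodular minimization from comparisons.
arXiv:2610.10518, 2026.

\bibitem{gls}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem{jensen}
P.~M.~Jensen and B.~Korte.
Complexity of matroid property algorithms.
\emph{SIAM Journal on Computing}, 11(1):184--190, 1982.

\bibitem{klmz}
D.~M.~Kane, S.~Lovett, S.~Moran, and J.~Zhang.
Active classification with comparison queries.
In \emph{Proceedings of FOCS}, 2017.

\bibitem{oki}
T.~Oki.
Weighted matroid intersection under minimum rank oracle.
arXiv:2611.10701, 2026.

\bibitem{pisier}
G.~Pisier.
Remarques sur un r\'esultat non publi\'e de B.~Maurey.
\emph{S\'eminaire d'Analyse Fonctionnelle}, 1980--1981.

\bibitem{schrijver}
A.~Schrijver.
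\emph{Combinatorial Optimization: Polyhedra and Efficiency}.
Springer, 2003.

\bibitem{tardos}
\'E.~Tardos.
A strongly polynomial algorithm to solve combinatorial linear programs.
\emph{Operations Research}, 34(2):250--256, 1986.

\bibitem{ventura}
P.~Ventura and F.~Eisenbrand.
A compact linear program for testing optimality of perfect matchings.
\emph{Operations Research Letters}, 31(6):429--434, 2003.

\end{thebibliography}

\end{document}
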